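# Picard modular surfaces are determined by their étale fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Picard modular surfaces have isomorphic étale fundamental groups if and only if they are conjugate under an automorphism of $\mathbb C$. No Galois action is assumed to be given. Thus, among torsion-free congruence lattices of the simplest type in $\mathrm{SU}(2,1)$, the finite quotients determine the CM field and the covolume. The proof recovers the universal abelian variety from the cup product relations between theta one-forms.

## 1. Introduction

### Conjugate ball quotients

Let $S$ be the quotient of a complex ball of dimension at least $2$ by a torsion-free lattice. The étale fundamental group of $S$ is the profinite completion of the lattice, and it does not change when $S$ is replaced by $\sigma S$ for $\sigma\in\operatorname{Aut}(\mathbb C)$. Stover [Sto19], following Milne and Suh [MS10], used this to construct non-commensurable lattices with isomorphic profinite completions. We consider the converse.

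**Question 1.1.** *If two ball quotients have isomorphic étale fundamental groups, are they conjugate?*

A positive answer implies that finite quotients detect volume and compactness. For these weaker questions, see [Rei18, Question 7.4], [Sto19] and [Kam26].

Let $E$ be a CM field, $E^+$ its maximal totally real subfield and $d=[E^+:\mathbb Q]$. A **Picard space** over $E$ is a non-degenerate Hermitian space $(V,h)$ of dimension $3$ which is indefinite at exactly one real place of $E^+$. Let $\mathbf G=\operatorname{Res}_{E^+/\mathbb Q}\mathrm{SU}(V)$. Its symmetric space is the two-dimensional ball $\mathbb B$. For a compact open subgroup $K\subset\mathbf G(\mathbb A_f)$, put
$$\Gamma_K=\mathbf G(\mathbb Q)\cap K,\qquad S_K=\Gamma_K\backslash\mathbb B .$$
When $\Gamma_K$ is torsion-free, we call $S_K$ a **Picard modular surface**. It is compact if and only if $d>1$. Stover's two-dimensional examples in [Sto19] are of this form.

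**Theorem 1.2.** *Let $S$ and $Y$ be Picard modular surfaces, possibly attached to different CM fields. The profinite groups $\pi_1^{\mathrm{\acute et}}(S)$ and $\pi_1^{\mathrm{\acute et}}(Y)$ are isomorphic if and only if $Y\cong\sigma S$ for some $\sigma\in\operatorname{Aut}(\mathbb C)$.*

### Arbitrary varieties

Most of the proof does not require $Y$ to be a ball quotient. Write $V_f=V\otimes_{\mathbb Q}\mathbb A_f$.

**Theorem 1.3.** *Let $\Gamma\subset\mathbf G(\mathbb Q)$ be an arithmetic subgroup, with closure $K$ in $\mathbf G(\mathbb A_f)$. Let $Y$ be a smooth connected quasi-projective complex variety, assumed projective if $d>1$, and let $\Delta=\pi_1(Y)$. Suppose given an isomorphism $\widehat\Delta\cong\widehat\Gamma$, and let $\rho\colon\widehat\Delta\to K$ be the resulting surjection.*

1. *There are a Picard space $V'$ over $E$, with group $\mathbf G'$, and an isometry $j\colon V_f\to V'_f$ such that $\rho'=j\rho j^{-1}$ maps $\Delta$ onto an arithmetic subgroup of $\mathbf G'(\mathbb Q)$.*
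2. *If $Y$ is projective, then $d>1$.*
3. *If $\Gamma=\Gamma_K$, then the induced map $\widehat\Delta\to\widehat{\rho'(\Delta)}$ has finite kernel.*

In particular, a torsion-free cocompact lattice in $\mathrm{PU}(2,1)$ with the same profinite completion as $\Gamma_K$ is arithmetic. Applying (2) to subgroups of finite index shows that a non-cocompact arithmetic lattice in $\mathrm{PU}(2,1)$ never has the same profinite completion as a cocompact lattice.

We do not answer Question 1.1 in higher dimensions, for non-congruence lattices, or for lattices defined by division algebras.

### Earlier work

Stover [Sto22] treated Question 1.1 for fake projective planes, using explicit finite covers. Hughes, Llosa Isenrich, Py, Stover and Vidussi [HLPSV25] proved that products of surface groups are profinitely rigid among residually finite Kähler groups. Xu [Xu26] proved that lattices in $\mathrm{PSL}_2(\mathbb C)$ are distinguished from one another by their finite quotients.

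Arithmetic information is usually extracted from a profinite completion by showing that the lattice has few linear representations, as in [BMRS20]. This fails for lattices in $\mathrm{PU}(2,1)$, which can surject onto other lattices with infinite kernel [Tol03].

We use instead the theta one-forms of Kazhdan [Kaz77] and Shimura [Shi79]. Cup products of one-forms were applied to profinite questions about ball quotients in [ST22] and [Sto25]. Our starting point is that theta one-forms satisfy a version of Riemann's addition formula, which is a relation in $H^2$ and is therefore visible in $\widehat\Gamma$. The idea of constructing an abelian variety from a solution of Riemann's relations is due to Mumford [Mum67]. His theorem concerns theta constants, whereas we have only gradients, so we give a separate argument.

### Outline of paper

Section 2 describes the conjugates of $S_K$. Section 3 constructs the theta one-forms and their relations, and section 4 transports them to $Y$. In section 5 we construct an abelian variety over $\mathbb C(Y)$, and from it the space $V'$. Section 6 shows that $V'$ is a Picard space. The theorems are proved in section 7.

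## 2. Preliminaries: conjugates of Picard modular surfaces

We use two consequences of the fact that $\dim V$ is odd.

Firstly, let $V'$ be a Hermitian space over $E$ of dimension $3$ and let $j\colon V_f\to V_f'$ be an $E\otimes\mathbb A_f$-linear similitude with multiplier $m$. Rescale the form on $V'$ so that it has the same discriminant as $h$. Then $m^3$, and hence $m$, is a norm. So a scalar multiple of $j$ is an isometry.

Secondly, two Picard spaces over $E$ with the same indefinite place are similar. Indeed, once their discriminants agree, so do their signatures, and Landherr's theorem applies.

**Proposition 2.1.** *Let $V,V'$ be Picard spaces over $E$ and let $j\colon V_f\to V'_f$ be an isometry. There is $\sigma\in\operatorname{Aut}(\mathbb C)$ such that $\sigma S_K\cong S'_{jKj^{-1}}$ for every $K$.*

*Proof.* The two invariant complex structures on the ball give complex conjugate surfaces, so we may use either. Let $\mathbf U=\operatorname{Res}_{E^+/\mathbb Q}\mathrm U(V)$ and let $\tau\colon E\to\mathbb C$ lie over the indefinite place. We get a Shimura datum $(\mathbf U,\mathbb B)$ by letting $z\in\mathbb C^\times$ act as $z/\bar z$ on the line representing a point of $\mathbb B$, and trivially on its orthogonal complement.

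For $g\in\mathbf U(\mathbb A_f)$, the connected component of $\operatorname{Sh}(\mathbf U,\mathbb B)$ containing $[x,g]$ is stable under $\mathbf G(\mathbb A_f)$, and its quotient by $K$ is $S_{gKg^{-1}}$. The determinant identifies the set of components with $E^1\backslash\mathbb A^1_{E,f}$, where the superscript denotes elements of relative norm $1$. By [Del79, §2.6], $\operatorname{Aut}(\mathbb C/\tau E)$ acts on this set through the reciprocity map and $s\mapsto(s/\bar s)^{\pm1}$. This action is transitive by Hilbert's Theorem 90. Hence $S_{gKg^{-1}}$ is conjugate to $S_K$, by an automorphism independent of $K$.

Now choose $\sigma$ so that $\sigma\tau$ lies over the indefinite place of $V'$. We apply the conjecture of Langlands on conjugation of Shimura varieties ([MS82], [Bor84], [Mil83, Theorem 7.1]). It identifies $\sigma\operatorname{Sh}(\mathbf U,\mathbb B)$ with the Shimura variety of the twist of $\mathbf U$ by a $\mathbf U^{\mathrm{ad}}$-torsor which is trivialised over $\mathbb A_f$. The identification is equivariant for the resulting isomorphism of finite adelic groups.

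Such a twist is the unitary group of a Hermitian space over $E$, and the adelic isomorphism is induced by a similitude. The real factors are permuted by $\sigma$ [MS10, Theorem 1.3], so we may take this space to be $V'$. The similitude then differs from $j$ by a scalar and an element of $\mathbf U'(\mathbb A_f)$. We conclude by applying the previous paragraph to $V'$. ∎

## 3. Theta one-forms

Choose $\delta\in E^\times$ with $\bar\delta=-\delta$ and give $V$ the symplectic form $\langle x,y\rangle=\operatorname{Tr}_{E/\mathbb Q}(\delta h(x,y))$. Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$.

For $c\in\mathbb Q_{>0}$, let $\mathcal S_c$ be the Schrödinger representation of the Heisenberg group of $V_f$. It is smooth and irreducible, and is given by operators $t(x)$ satisfying
$$t(x)t(y)=\psi(c\langle x,y\rangle/2)\,t(x+y).\tag{1}$$
Let $(\mathcal S_{c,\infty},t_\infty)$ be the corresponding space of Schwartz vectors for $V\otimes\mathbb R$. We use the following facts from [Wei64] and [GR91, §3.1].

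* Up to scalars, there is a unique continuous functional $\Theta$ on $\mathcal S_{c,\infty}\otimes\mathcal S_c$ invariant under $t_\infty(x)\otimes t(x)$ for all $x\in V$. The same holds for $V^2$. If $v\ne0$, then $\Theta(v\otimes\cdot)\ne0$.
* The groups $\mathbf G(\mathbb R)$ and $\mathbf G(\mathbb A_f)$ act on the two factors by the Weil representation. We have $\gamma t(x)\gamma^{-1}=t(\gamma x)$, and $\Theta$ is $\mathbf G(\mathbb Q)$-invariant.

We describe $\mathcal S_{c,\infty}$ by the Fock model (compare [BW00, Chapter VIII]), identifying the models for different $c$ by scaling. Write $V\otimes_{\mathbb Q}\mathbb C=\bigoplus_\tau V_\tau$, summed over the embeddings $\tau\colon E\to\mathbb C$. This space acts through the derivative of $t_\infty$.

Each definite place contributes three variables, and for one $\tau$ above that place, $V_\tau$ acts by multiplication by linear forms in them. The indefinite place contributes variables $z_1,z_2,w$, and for one $\tau$ above it, $V_\tau$ acts as the span of $z_1,z_2,\partial_w$. These embeddings form a CM type $\Phi_\delta$. Changing the sign of $\delta$ at a place exchanges $\tau$ and $\bar\tau$, so every CM type occurs.

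For $\zeta$ in the unit ball of $\mathbb C^2$, consider the closed holomorphic $\mathcal S_{c,\infty}$-valued one-form
$$v=d_\zeta\bigl(w^{-1}e^{w\,\zeta\cdot z}\bigr)=e^{w\,\zeta\cdot z}\,(z_1\,d\zeta_1+z_2\,d\zeta_2).$$
The operators $wz_i$ and $\partial_w\partial_{z_i}$ generate the complexified Lie algebra of $\mathrm{SU}(2,1)$. They act on $w^{-1}e^{w\zeta\cdot z}$ in the same way as the vector fields $\partial_{\zeta_i}$ and $\zeta_i(\zeta_1\partial_{\zeta_1}+\zeta_2\partial_{\zeta_2})$. The compact factors fix $v$. Hence $v$ is a $\mathbf G(\mathbb R)$-equivariant form on $\mathbb B$, holomorphic for one of the two complex structures.

Suppose given linear maps $D_c$ from $\mathcal S_c$ to a space equipped with a bilinear product $\wedge$. Let $\mathcal F_c$ be the space of functions $x\mapsto D_c(t(x)\varphi)$ on $V_f$, for $\varphi\in\mathcal S_c$. We say that $D=(D_c)$ satisfies the **Riemann relations** if the following hold.

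**(R1)** If $u\in E^\times$ and $u\bar u\in\mathbb Q$, then $\mathcal F_{cu\bar u}=\{x\mapsto f(ux):f\in\mathcal F_c\}$.

**(R2)** The functions $f(x+y)\wedge f'(x-y)$ with $f,f'\in\mathcal F_c$ span the same space as the functions $g(x)\wedge g'(y)$ with $g,g'\in\mathcal F_{2c}$.

Write $\mathcal H^i(\Gamma,W)=\varinjlim H^i(\Gamma_1,W)$, where $\Gamma_1$ runs over subgroups of finite index. Fix $x_0\in V$ with $h(x_0,x_0)\neq0$.

**Proposition 3.1.** *There are $\widehat\Gamma$-equivariant maps $D_c\colon\mathcal S_c\to\mathcal H^1(\Gamma,\mathbb C)$ with the following properties.*

1. *They satisfy the Riemann relations for the cup product.*
2. *There is $\varphi_0\in\mathcal S_1$ such that $D_1(t(x_0/N!)\varphi_0)\ne0$ for all large $N$.*
3. *Suppose that $d>1$ and $\tau\in\Phi_\delta$. For $a\geq1$ there are non-zero maps $D^{(a)}\colon\mathcal S_1\to\mathcal H^1(\Gamma,\operatorname{Sym}^aV_\tau^\vee)$ such that each $D^{(2a)}(\varphi)\cup D_1(\varphi')$ is a finite sum of classes $D^{(a)}(\varphi_i)\cup D^{(a)}(\varphi_i')$. Here coefficients are multiplied in the symmetric algebra.*

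*Proof.* Let $D_c(\varphi)$ be the class of the closed form $\Theta(v\otimes\varphi)$. This form is invariant under the stabiliser of $\varphi$ in $\Gamma$, and the construction is equivariant. A non-zero form has non-zero class, because holomorphic functions on an arithmetic quotient of $\mathbb B$ are constant (by Koecher's principle when $d=1$).

(1) Let $m\in\{1,2\}$ and let $\gamma\in\mathrm{GL}_m(E)$ satisfy ${}^t\bar\gamma\gamma=c'/c$. Then $\gamma$ is a symplectic isomorphism $(V^m,c'\langle\,,\rangle)\to(V^m,c\langle\,,\rangle)$. It induces isomorphisms $\gamma_\infty,\gamma_f$ of Schrödinger representations. By uniqueness, $\gamma_\infty\otimes\gamma_f$ preserves $\Theta$ up to a non-zero scalar.

In the Fock model, $\gamma_\infty$ acts on the $m$ copies of $z$ by a unitary matrix and on the $m$ copies of $w$ by the conjugate matrix. For $m=1$, it therefore multiplies $v$ by a constant. For $m=2$, it multiplies
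$$v\wedge v=\det(z^{(1)},z^{(2)})\,e^{\zeta\cdot(w^{(1)}z^{(1)}+w^{(2)}z^{(2)})}\,d\zeta_1\wedge d\zeta_2$$
by a constant. Taking $\gamma=u$ gives (R1), and taking $\gamma(x,y)=(x+y,x-y)$ gives (R2).

(2) Choose $\varphi_0$ with $\Theta(v\otimes\varphi_0)\ne0$. For $x\in V$ we have $\Theta(v\otimes t(x)\varphi_0)=\Theta(t_\infty(-x)v\otimes\varphi_0)$. This is non-zero when $x$ is small in $V\otimes\mathbb R$.

(3) Let $D^{(a)}(\varphi)$ be the class of $\Theta(\xi^av\otimes\varphi)$, regarded as a polynomial in $\xi\in V_\tau$. This is a closed holomorphic form, non-zero for some $\varphi$.

Its coefficients lie in a subbundle on which the flat Hermitian form is definite. This is clear at a definite place. At the indefinite place it follows from
$$(\xi_1z_1+\xi_2z_2+\xi_0\partial_w)^av=\bigl((\xi_1+\xi_0\zeta_1)z_1+(\xi_2+\xi_0\zeta_2)z_2\bigr)^av .$$
Pairing the form with its conjugate and integrating against a Kähler form on the compact quotient shows that its class is non-zero.

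For a binary form $P$ of degree $2a$, put $v_P=P(\xi\otimes1,1\otimes\xi)(v\wedge v)$. If $\gamma\in\mathrm{GL}_2(E)$ is unitary, then $\gamma_\infty v_P$ is a non-zero constant multiple of $v_{\tau(\gamma)P}$. Hence $P$ and $\tau(\gamma)P$ give the same space of forms $\Theta(v_P\otimes\mathcal S_1^{\otimes2})$. The matrices $\tau(\gamma)$ are Zariski dense in $\mathrm{GL}_2(\mathbb C)$, so $X_1^{2a}$ is a linear combination of translates of $X_1^aX_2^a$. This gives the relation. ∎

## 4. Transport of theta one-forms

Until the end of section 6 we work under the hypotheses of Theorem 1.3. The group $K$ is open by strong approximation. By the Lefschetz hyperplane theorem, or by taking a product with $\mathbb P^1$, we may assume that $Y$ is a surface.

Fix a prime $\ell$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. An algebraic representation $W$ of $\mathbf G_{\mathbb C}$ then becomes a continuous representation of $\widehat\Gamma=\widehat\Delta$, and so a local system on $Y$. Write $\mathcal H^i(Y,W)=\varinjlim H^i(Y_1,W)$, over connected finite étale covers $Y_1$.

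**Lemma 4.1.** *There are natural equivariant isomorphisms $\mathcal H^1(\Gamma,W)\cong\mathcal H^1(Y,W)$. Every linear relation between cup products of pairs of classes of degree one which holds for $\Gamma$ also holds for $Y$.*

*Proof.* For a finitely generated group with finite coefficients, the map from the cohomology of the profinite completion is bijective in degree $1$ and injective in degree $2$ [Ser97, I.2.6]. The groups $H^1$ are finite, so this remains true after passing to the limit and extending scalars. Thus a relation for $\Gamma_1$ holds in the continuous cohomology of $\widehat\Gamma_1$, and can be pulled back to $Y_1$. ∎

For a finite place $\lambda$ of $E$, write $V_\lambda=V\otimes_EE_\lambda$.

**Lemma 4.2.** *The local system $V_\lambda$ has infinite monodromy on the components of the general fibre of any non-constant rational function on $Y$.*

*Proof.* Suppose not. Pass to a finite étale cover on which the monodromy group is torsion-free, blow up, and take the Stein factorisation. We obtain a surjective morphism $Y_1\to C$ to a smooth curve, whose general fibre is connected and has trivial monodromy.

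The representation factors through the fundamental group of an open subset of $C$. A loop around an omitted point has a power which lifts to a contractible loop in $Y_1$. By torsion-freeness, the representation therefore factors through the surjection $\pi_1(Y_1)\to\pi_1(C)$.

The image is non-abelian, so $C$ has negative Euler characteristic. Hence $H^1(C,\mathfrak{sl}(V_\lambda))\neq0$, and so $H^1(Y_1,\mathfrak{sl}(V_\lambda))\ne0$. By Lemma 4.1, this contradicts the vanishing of $H^1(\Gamma_1,\mathfrak{su}(2,1))$ for lattices $\Gamma_1$ in $\mathrm{SU}(2,1)$ (Weil; [GR70, Theorem 1.10]). ∎

Let $k$ be an algebraic closure of $\mathbb C(Y)$, let $\Pi=\operatorname{Gal}(k/\mathbb C(Y))$ and let $T=\Omega^1_{k/\mathbb C}$. The group $\Pi$ surjects onto $K$. Using a basis defined over $\mathbb C(Y)$, we identify $T$ with $k^2$ and $\bigwedge^2T$ with $k$.

Deligne's splitting of mixed Hodge structures gives $H^1(Y_1,\mathbb C)=I^{1,0}\oplus I^{1,1}\oplus I^{0,1}$, compatibly with pullbacks and cup products. The first two summands form the space of logarithmic one-forms. Logarithmic forms are closed and inject into cohomology [Del71].

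Transporting $D_c$ and projecting away from $I^{0,1}$, we therefore get $\Pi$-equivariant maps
$$D_c^+\colon\mathcal S_c\to T,$$
with values in closed forms, which satisfy the Riemann relations. The same construction on the complex conjugate variety $\overline Y$ gives maps $D_c^-$. The kernels of the two projections are $I^{0,1}$ and $I^{1,0}$, which intersect trivially.

**Proposition 4.3.** *For each $\delta$, at least one of $D^+,D^-$ has the following property. For every $c\in2^{\mathbb Z}$, there is a finite-dimensional subspace of $\mathcal F_c$ whose values at each point of $V_f$ span $T$ over $k$.*

*Proof.* By Proposition 3.1(2), one of the two systems is non-zero on $t(x_0/N!)\varphi_0$ for all $N$ in an infinite set $I$. By symmetry we may suppose that it is $D^+$.

*Step 1: the image of $D_1^+$ spans $T$.* Suppose not. Then the forms in the image are proportional over $k$. Since they are closed, the differentials of their ratios are all proportional too. The ratios thus generate a $\Pi$-stable field of transcendence degree at most $1$. It lies in the algebraic closure $k_0$ of $\mathbb C(y)$ for some non-constant $y\in\mathbb C(Y)$.

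The normal subgroup $\Pi_0=\operatorname{Gal}(k/k_0\mathbb C(Y))$ fixes the ratios and has finite orbits on the forms. So it acts on $D_1^+(\mathcal S_1)$ by complex scalars.

Choose a place $\mathfrak p$ of $E^+$ above a prime $p$ which splits completely in $E$, and let $G_{\mathfrak p}\cong\mathrm{SL}_3(\mathbb Q_p)$ be the corresponding factor of $\mathbf G(\mathbb A_f)$. By Lemma 4.2, the projection of $\rho(\Pi_0)$ to $G_{\mathfrak p}$ is infinite. It is normalised by an open subgroup, so it is open. Taking commutators with $K\cap G_{\mathfrak p}$, we find an open subgroup $J\subset G_{\mathfrak p}$ which acts trivially on $D_1^+(\mathcal S_1)$. We may assume that $J$ fixes $\varphi_0$.

Let $x=x_0/N!$ with $N\in I$ large, and let $m=\operatorname{ord}_p(N!)$. Fix a large integer $b$. Using an orthogonal basis containing $x_0$, choose $\gamma\in J$ which multiplies the $\mathfrak p$-component of $x_0$ by $\exp(p^{m+b}\delta)$. Then $s=\gamma x-x$ is small enough that $t(s)\varphi_0=\varphi_0$, while $\langle x,s\rangle\in\mathbb Q_p$ has valuation $b-m+O(1)$. By (1),
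$$\gamma\,t(x)\varphi_0=\psi(-\langle x,s\rangle/2)\,t(x)\varphi_0 .$$
For large $N$ the scalar is not $1$. This is a contradiction.

*Step 2: propagation.* Call $\Sigma\subset V_f$ **$(c,i)$-regular** if there is a finite-dimensional subspace of $\mathcal F_c$ whose values at each point of $\Sigma$ span a $k$-space of dimension at least $i$. We have the following implications.

* (a) If $\Sigma$ is $(c,1)$-regular and $\{0\}$ is $(c,2)$-regular, then $\frac12\Sigma$ is $(2c,2)$-regular. This follows from (R2) with $x=y$.
* (b) If $\Sigma$ is $(c,2)$-regular, then $\frac12(\Sigma-\Sigma)$ is $(2c,1)$-regular. This follows from (R2) with $x+y,x-y\in\Sigma$.
* (c) $\Sigma$ is $(4c,i)$-regular if and only if $2\Sigma$ is $(c,i)$-regular. This is (R1) with $u=2$.

By Step 1, $\{0\}$ is $(1,2)$-regular. Applying (a), (b) and (c) in turn, we see that if $\Sigma$ is $(1,1)$-regular, then so is $\frac12(\Sigma-\Sigma)$.

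Let $O=Kx_0$. By equivariance, $\bigcup_{N\in I}O/N!$ is $(1,1)$-regular. We claim that $(O-O)-(O-O)$ is a neighbourhood of $0$ in $V_f$. It suffices to check this place by place, for an open product subgroup of $K$.

At any finite place of $E^+$, the local orbit is open in the quadric $h(x,x)=h(x_0,x_0)$. Subtraction is a submersion at a pair of non-proportional points of this quadric. So the second difference set contains a neighbourhood of $0$.

At almost every place, the local orbit consists of all integral points of the quadric, and $h(x,x)$ is a unimodular quadratic form of rank $6$. The orthogonal complement of any integral vector $s$ contains a hyperbolic plane. Hence there is an integral vector $s'$ orthogonal to $s$ such that both $s'\pm s/2$ lie on the quadric. The difference set is thus the whole lattice. This proves the claim.

It follows that $V_f$ is $(1,1)$-regular. Applying (a) twice, it is $(2,2)$-regular and $(4,2)$-regular. Now (c) gives the result for all $c\in2^{\mathbb Z}$. ∎

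## 5. Construction of an abelian variety

We first record a form of the classical principle that functions with an algebraic addition theorem come from algebraic groups.

**Lemma 5.1.** *Let $A$ be a divisible abelian group. Let $R$ be a $k$-algebra of functions $A\to k$, stable under translations and under $x\mapsto-x$. Suppose that for each $r\in R$ we can write*
$$r(x+y)=a(x,y)/b(x,y)\tag{2}$$
*with $a,b\in R\otimes_kR$ and $b$ nowhere zero. Then $R$ is a domain.*

*Let $L\subset\operatorname{Frac}R$ be generated by the translates of a finite subset of $R$ which is stable under $x\mapsto-x$. Then $L$ is the function field of a connected commutative algebraic group $\mathcal G_L$, whose group law is given by $r\mapsto r(x+y)$. The action of $A$ on $L$ comes from a homomorphism $A\to\mathcal G_L(k)$ with Zariski dense image.*

*Proof.* Fix finitely many elements of $R$. Let $R_0$ be a finitely generated subalgebra such that the corresponding $a$ and $b$ lie in $R_0\otimes R_0$. The zero sets of the translates of our elements are zero sets of elements of $R_0$. Taken as closed sets, they therefore generate a Noetherian topology on $A$, which is translation invariant.

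A divisible group acts trivially on a finite set, so each irreducible component is translation invariant. Thus $A$ is irreducible. Applying this to two elements with product zero shows that $R$ is a domain.

The field $L$ is contained in $\operatorname{Frac}R_0$, so is finitely generated. Let $W$ be a model of $L$ and let $Z=\operatorname{Spec}R_0$. For $r$ in our finite set, $r(x+y)$ is a rational function on $Z\times Z$. Its specialisation at each point of $A$, in either variable, lies in $L$. These points are dense in $Z$, so the function descends to $W\times W$.

We obtain a commutative and associative rational law on $W$. The map $(x,y)\mapsto(x+y,y)$ is birational, with inverse $(x,y)\mapsto(x-y,y)$. Weil's theorem on birational group laws [Wei55] now gives $\mathcal G_L$.

Each element of $A$ acts by a birational map which commutes with the translations of $\mathcal G_L$, so it is itself a translation. An $A$-invariant element $a/b$ of $\operatorname{Frac}R$ satisfies $a(x)b(y)=a(y)b(x)$, so is constant. Hence the image of $A$ is dense. ∎

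Choose any $\delta$. Replacing $Y$ by $\overline Y$ if necessary, which does not change $\Delta$, we assume that $D^+$ satisfies Proposition 4.3.

**Proposition 5.2.** *There is an abelian variety $B$ over $\mathbb C(Y)$ of dimension at most $3d+2$, with an embedding $E\to\operatorname{End}(B)\otimes\mathbb Q$, such that for every prime $p$ there is an $E\otimes\mathbb Q_p$-linear $\Pi$-equivariant injection*
$$V\otimes\mathbb Q_p\longrightarrow T_p(B)\otimes\mathbb Q .$$

*Proof. Step 1: the groups.* For $c\in2^{\mathbb Z}$, let $\mathcal P_c$ be the $k$-span of the coordinates of the elements of $\mathcal F_c$. Setting $y=0$ in (R2) and using Proposition 4.3, we get
$$\mathcal P_{2c}=\operatorname{span}_k\{f\wedge f':f,f'\in\mathcal F_c\}.\tag{3}$$
All these functions are locally constant and $\mathbb C$ is uncountable. So by Proposition 4.3 we can choose $f,f'$ such that $f\wedge f'$ is nowhere zero.

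Let $R_c$ be the algebra of functions $a/b$ on $V_f$, where $a,b$ are homogeneous polynomials of the same degree in elements of $\mathcal P_c$ and $b$ is nowhere zero. By (3), $R_{2c}\subset R_c$. By (1), $\mathcal F_c$ is stable under the twisted translations
$$f^s(x)=\psi(c\langle x,s\rangle/2)\,f(x+s),$$
and each $f$ is fixed by all $s$ in a compact open subgroup. Hence $R_c$ is stable under translations, and each of its elements is periodic under a compact open subgroup. By (R1), $R_c$ is stable under $E^1$.

For vectors in $k^2$ we have $(f_1\wedge f_2)(f_1'\wedge f_2')=\det(f_i\wedge f_j')$. Combining this with (R2) and (3), we see that for $P,P'\in\mathcal P_1$, the function $P(x+y)P'(x-y)$ is a form of bidegree $(2,2)$ in elements of $\mathcal P_1$ evaluated at $x$ and at $y$. Taking $P'$ nowhere zero shows that $R_1$ satisfies (2).

Thus Lemma 5.1 applies. Put $\mathcal K_c=\operatorname{Frac}R_c$ for $c=1,2,4$, and put $\mathcal G=\varprojlim_L\mathcal G_L(k)$. This system has surjective transition maps and a countable cofinal subset, so $\mathcal G$ surjects onto each term. The group $\mathcal G$ acts faithfully on $\mathcal K_1$, preserves $\mathcal K_2$ and $\mathcal K_4$, and commutes with translation by $V_f$.

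Choose a finite-dimensional subspace $M\subset\mathcal F_1$ as in Proposition 4.3. Choose another such subspace $M'\subset\mathcal F_2$, large enough to express $f(x+y)\wedge f'(x-y)$ through (R2) for all $f,f'\in M$. We may assume that both are stable under $K$ and under $x\mapsto-x$.

Let $P_0$ and $P_0'$ be nowhere zero linear combinations of the coordinates of $M$ and $M'$ respectively. Let $L_0$ be generated by the translates of the coordinates of $M/P_0$ and $M'/P_0'$. Write $\mathcal G_0=\mathcal G_{L_0}$, and define $\mathcal N$ by the exact sequence
$$0\to\mathcal N\to\mathcal G\to\mathcal G_0(k)\to0.\tag{4}$$

*Step 2: $\mathcal N$ is a closed subgroup of $\widehat{\mathbb Z}^{6d}$.* Put $u_s=P_0^s/P_0$. Since $\mathcal S_1$ is irreducible, the twisted translates of $M$ span $\mathcal F_1$. Hence the $u_s$ generate $\mathcal K_1$ over $L_0$. For $f,f'\in M$, (R2) gives
$$f(x+s)\wedge f'(x+s')=\sum_i g_i\Bigl(x+\frac{s+s'}2\Bigr)\wedge g_i'\Bigl(\frac{s-s'}2\Bigr),\qquad g_i,g'_i\in M'.$$
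We can choose $f,f'$ so that this is not identically zero. Consequently
$$P_0(x+s)P_0(x+s')\in L_0^\times\cdot P_0'\Bigl(x+\frac{s+s'}2\Bigr).$$
Comparing the pairs $(s,s')$ and $(s+s',0)$, we obtain $u_{s+s'}\in L_0^\times u_su_{s'}$.

Let $\Lambda\subset V_f$ be a compact open subgroup on which $u_s=1$. For $n\in\mathcal N$, the map $s\mapsto n(u_s)/u_s$ is a character of $V_f/\Lambda\cong(\mathbb Q/\mathbb Z)^{6d}$, and it determines $n$. This proves the assertion. It also shows that $\mathcal K_1/L_0$ is algebraic, so $\mathcal G_L\to\mathcal G_0$ is an isogeny whenever $L\supset L_0$.

*Step 3: $|\mathcal G[2]|\le16$.* Let $c\in\{1,2\}$ and suppose that $n\in\mathcal G$ fixes $\mathcal K_{2c}$. Choose a nowhere zero $P\in\mathcal P_c$. By (3), $n$ multiplies all the determinants $(f/P)\wedge(f'/P)$, for $f,f'\in\mathcal F_c$, by the same factor. Hence there is a unique $g_n\in\mathrm{GL}_2(\mathcal K_c)$ such that $n(f/P)=g_n\cdot f/P$ for all $f\in\mathcal F_c$.

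Translation by $s$ sends $f/P$ to $(P/P^s)\cdot f^s/P$, and it commutes with $n$. The class of $g_n$ in $\mathrm{PGL}_2(\mathcal K_c)$ is therefore translation invariant, and so lies in $\mathrm{PGL}_2(k)$. This class determines the action of $n$ on $\mathcal K_c$. Thus the automorphisms of $\mathcal K_c$ induced by such $n$ form a subgroup of $\mathrm{PGL}_2(k)$.

By (R1), $\mathcal K_4$ is generated by the functions $r(2x)$ with $r\in R_1$. Restricting (2) to the diagonal shows that these are pullbacks under multiplication by $2$ on the groups $\mathcal G_L$. So $\mathcal G[2]$ fixes $\mathcal K_4$. An elementary abelian $2$-subgroup of $\mathrm{PGL}_2(k)$ has order at most $4$. Applying this to $\mathcal K_2/\mathcal K_4$ and then to $\mathcal K_1/\mathcal K_2$ proves the bound.

The sequence (4) gives an exact sequence $\mathcal G[2]\to\mathcal G_0[2]\to\mathcal N/2\mathcal N$. Hence $|\mathcal G_0[2]|\le2^{6d+4}$. The maximal abelian quotient $B$ of $\mathcal G_0$ therefore has dimension at most $3d+2$.

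*Step 4: Tate modules.* The map $V_f\to\mathcal G$ is injective. Indeed, if its kernel were non-zero, it would contain a non-zero $y\in\Lambda$. But a direct calculation gives $u_s(x+y)=\psi(\langle y,s\rangle)u_s(x)$ for such $y$, and this scalar is not $1$ for all $s$.

By Step 2, the kernel of $V_f\to\mathcal G_0(k)$ therefore contains no non-zero divisible subgroup. It does contain a compact open subgroup. So we obtain injections $V\otimes\mathbb Q_p\to T_p(\mathcal G_0)\otimes\mathbb Q$.

Let $\gamma\in\Pi$ act on functions by $(\gamma r)(x)=\gamma\bigl(r(\rho(\gamma)^{-1}x)\bigr)$. By equivariance of $D^+$, this action preserves $L_0$ and has open stabilisers. It is semilinear and respects the group law. Hence $\mathcal G_0$ and $B$ descend to $\mathbb C(Y)$, and $V_f\to\mathcal G_0(k)$ is $\Pi$-equivariant.

The group $\Pi$ acts on the Tate module of the toric part of $\mathcal G_0$ through a finite quotient. No non-zero vector of $V\otimes\mathbb Q_p$ has a finite $K$-orbit. So the maps to $T_p(B)\otimes\mathbb Q$ are still injective.

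*Step 5: the action of $E$.* For $u\in E^1$, let $u^*r(x)=r(ux)$ and let $L=L_0\cdot u^*L_0$. The two embeddings of $L_0$ in $L$ give two isogenies $\mathcal G_L\to\mathcal G_0$ over $\mathbb C(Y)$. Their quotient induces an element of $\operatorname{End}(B)\otimes\mathbb Q$ which acts as $u$ on each $V\otimes\mathbb Q_p$.

The image of $V_f$ is dense in $B$, so an endomorphism is determined by its restrictions to these spaces. Since $E^1$ generates $E$ as a $\mathbb Q$-algebra, we obtain the required action. ∎

**Corollary 5.3.** *There are a Hermitian space $V'$ over $E$ of dimension $3$ and an isometry $j\colon V_f\to V'_f$ such that $j\rho j^{-1}$ maps $\Delta$ into $\mathrm{SU}(V')(E^+)$. The local system $V'$ on $Y$ underlies a polarised variation of Hodge structure of type $\{(-1,0),(0,-1)\}$ with an action of $E$. The Hodge numbers of $V'_\tau$ are the signature of $V'$ at $\tau$.*

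*Proof.* Extend $B$ to an abelian scheme over a Zariski open subset $U\subset Y$. Let $H$ be the first rational homology group of a fibre. It is a semisimple $E[\pi_1(U)]$-module [Del71, §4.2], and $\dim_EH\le(6d+4)/2d\le5$.

For each $\lambda$, $H\otimes_EE_\lambda$ contains the absolutely irreducible representation $V_\lambda$ of dimension $3$. The absolutely irreducible constituents of an irreducible module all have the same dimension. Hence $H$ has a unique irreducible submodule $V'$ of dimension $3$, and $V'_\lambda\cong V_\lambda$ for every $\lambda$. In particular, $\pi_1(U)$ acts on $V'$ through $\Delta$, with determinant $1$.

For almost all $\lambda$, the $K$-stable lattices in $V_\lambda$ are all homothetic. After rescaling, our isomorphisms therefore assemble into an isomorphism $j\colon V_f\to V'_f$.

The complement of $V'$ has no absolutely irreducible constituent of dimension $3$. So $V'$ is a sum of isotypic components of $H$, and hence a sub-variation of Hodge structure. Its period map takes values in a bounded domain, so the variation extends from $U$ to $Y$.

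The representations $V_\tau$ are pairwise non-isomorphic, so $\operatorname{End}_{\mathbb Q[\Delta]}(V')=E$. The involution defined by a polarisation therefore preserves $E$. It is positive, so it is complex conjugation. Thus the polarisation has the form $\operatorname{Tr}_{E/\mathbb Q}(\delta h')$ for a $\Delta$-invariant Hermitian form $h'$, whose signatures are the Hodge numbers.

Finally, $j^*h'$ is $K$-invariant, so $j$ is a similitude. We rescale as in section 2. ∎

## 6. The signature

The space $V'$ is indefinite at some place, since $\Delta$ has infinite image and preserves a lattice. We shall show that there is only one such place.

**Lemma 6.1.** *At each indefinite place of $V'$, the period map has generic rank $2$.*

*Proof.* The period map takes values in a ball in $\mathbb P^2$ and is equivariant for a Zariski dense subgroup of $\mathrm{SL}_3(\mathbb C)$. So it is not constant.

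Suppose that it has rank $1$. Its image is then locally an analytic plane curve. The projective vector fields tangent to this image form a proper subalgebra of $\mathfrak{sl}_3$ normalised by the monodromy, so this subalgebra is zero.

We use the classical projective curvature of a plane curve which is neither a line nor a conic [Car37]. Its cube is an invariant of the unparametrised curve. This cube is a universal rational expression in the coefficients of the third order differential equation of any parametrisation and their derivatives. If it is constant, then the curve is part of an orbit of a one-parameter group. In our case it is therefore defined and non-constant.

Over $U$, the connection and the Hodge filtration are algebraic. A rational section of the Hodge line bundle, differentiated along a general rational vector field, satisfies a third order equation with coefficients in $\mathbb C(Y)$. So the cube of the curvature is a non-constant rational function on $Y$, and the period map is locally constant on its general fibre.

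The monodromy group of a component of this fibre fixes a point of $\mathbb P^2$ and is normal in the full monodromy group. It is therefore central, contradicting Lemma 4.2. ∎

The next proof uses the infinitesimal method of Green and Voisin [Gre89], [Voi88]. We use the Hodge decomposition for cohomology with coefficients in a polarised complex variation of Hodge structure [Zuc79, §2].

**Lemma 6.2.** *Suppose that $Y$ is projective. Let $W$ be an irreducible polarised complex variation of Hodge structure with Hodge numbers $h^{1,0}=2$ and $h^{0,1}=1$, whose period map has generic rank $2$. There is $a_0$ such that $H^1(Y_1,\operatorname{Sym}^aW)$ has pure type $(a+1,0)$ for all $a\ge a_0$ and all finite étale covers $Y_1$ of $Y$.*

*Proof.* By complex conjugation, it suffices to show that $\operatorname{Fil}^1H^1(Y_1,\operatorname{Sym}^a\overline W)=0$. Let $\omega$ and $Q$ be the Hodge bundles of $\overline W$, of ranks $1$ and $2$, and let $\theta\colon\omega\to Q\otimes\Omega^1$ be the Higgs field. Put
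$$\mathcal E_a=\omega^{-1}\otimes\operatorname{Sym}^{a+1}Q\otimes\Omega^2 .$$

Let $C$ be a smooth member of a fixed very ample linear system. The restriction of $W$ to $C$ is irreducible, so its Higgs bundle is stable of degree $0$ [Sim92]. Every non-zero subbundle of $Q|_C$ is killed by $\theta$, so has negative degree. Thus the maximal slope of $\mathcal E_a|_C$ is at most $-(a+1)/2+O(1)$, uniformly in $C$. For large $a$, it follows that $H^0(Y_1,\mathcal E_a)=0$ for every $Y_1$.

Let $\mathrm{DR}$ be the holomorphic de Rham complex of $\operatorname{Sym}^a\overline W$. For $q\ge2$, its graded piece $\operatorname{Gr}^q\mathrm{DR}$ is
$$\omega^q\operatorname{Sym}^{a-q}Q\to\omega^{q-1}\operatorname{Sym}^{a-q+1}Q\otimes\Omega^1\to\omega^{q-2}\operatorname{Sym}^{a-q+2}Q\otimes\Omega^2 ,$$
where the differentials are non-zero multiples of $\theta\wedge{}$. For $q=1$, the last term, which would be $\mathcal E_a$, is omitted.

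On the Zariski open set $U_1\subset Y_1$ where the period map has rank $2$, the displayed complexes are Koszul complexes of a regular sequence of length $2$. They are therefore exact in degrees $0$ and $1$. It follows that $\mathbb H^1(U_1,\operatorname{Fil}^2\mathrm{DR})=0$, and that the morphism
$$\operatorname{Fil}^1\mathrm{DR}\to\operatorname{Gr}^1\mathrm{DR}\xrightarrow{\ \theta\wedge\ }\mathcal E_a[-1]$$
is injective on $\mathbb H^1(U_1,\cdot)$.

This morphism is defined on all of $Y_1$, where $\mathcal E_a$ has no sections. Hence every class in $\operatorname{Fil}^1H^1(Y_1,\operatorname{Sym}^a\overline W)$ restricts to zero on $U_1$. Restriction is injective on $H^1$, because $\pi_1(U_1)\to\pi_1(Y_1)$ is surjective. ∎

**Proposition 6.3.** *The space $V'$ is a Picard space.*

*Proof.* Suppose that $V'$ has two indefinite places. Then $d>1$, so $Y$ is projective. Choose embeddings $\tau_1,\tau_2$ above these places such that the variations $W_i=(V'_{\tau_i})^\vee$ satisfy $h^{1,0}(W_1)=2$ and $h^{0,1}(W_2)=2$. Now make a new choice of $\delta$, such that $\tau_1,\tau_2\in\Phi_\delta$.

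Apply Proposition 3.1(3) to $\tau_1$, with $a$ large, and transport the classes to $Y$. By Corollary 5.3, the coefficient system $V_{\tau_1}^\vee$ becomes $W_1$.

Choose a non-zero class $\alpha=D^{(2a)}(\varphi)$. By Lemma 6.2, it is represented on a finite cover by a holomorphic one-form with values in the top Hodge bundle of $\operatorname{Sym}^{2a}W_1$. Lemma 6.2 also shows that products of classes $D^{(a)}(\varphi_i)$ have type $(2a+2,0)$. Hence $\alpha\cup D_1(\varphi')$ has this type for every $\varphi'$.

Write $D_1^-(\varphi')=\bar\beta$, where $\beta$ is a holomorphic one-form. Comparing types gives $\alpha\cup\bar\beta=0$. So, on a suitable finite cover,
$$\int\{\alpha,\alpha\}\wedge\beta\wedge\bar\beta=0,$$
where the braces combine the flat Hermitian pairing with the wedge product. This pairing is definite on the top Hodge bundle. The integrand is therefore a non-zero constant times $|\alpha\wedge\beta|^2$ times the volume form, and so $\alpha\wedge\beta=0$.

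Since $\alpha\ne0$, all the forms $\beta$ are pointwise proportional. Thus $D^-$ does not have the property in Proposition 4.3. The same argument for $\tau_2$ on $\overline Y$ shows that $D^+$ does not have it either. This contradicts Proposition 4.3. ∎

## 7. Fundamental groups and conjugation

We need the profinite version of a theorem of Hirshon [Hir77]; see also [CRe14].

**Lemma 7.1.** *Let $P$ be a topologically finitely generated profinite group. A continuous endomorphism $f$ of $P$ with open image has finite kernel.*

*Proof.* The subgroups $P_i=f^i(P)$ are open, and $f$ induces surjections of finite sets $P_i/P_{i+1}\to P_{i+1}/P_{i+2}$. These are bijective for all $i\geq m$, for some $m$. Hence any $x\in P_m\cap\ker f$ lies in every $P_i$.

Let $H\subset P$ be an open subgroup. There are only finitely many open subgroups of bounded index, so $f^{-i}(H)=f^{-i'}(H)$ for some $i<i'$. Write $x=f^i(y)$. Then $f^{i'}(y)=1$, so $x\in H$. Thus $P_m\cap\ker f$ is trivial. ∎

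*Proof of Theorem 1.3.* Take $V'$ and $j$ from Corollary 5.3. By Proposition 6.3, $V'$ is a Picard space. Put $K'=jKj^{-1}$, so that $\rho'(\Delta)$ is a subgroup of $\Gamma'_{K'}$ which is dense in $K'$.

Choose a neat open subgroup $K_1\subset K$ and put $K_1'=jK_1j^{-1}$. Let $Y_1$ be the cover of $Y$ with fundamental group $\Delta_1=\Delta\cap\rho^{-1}(K_1)$. The period map $Y_1\to S'_{K_1'}$ is algebraic by Borel's theorem [Bor72], and it is dominant by Lemma 6.1. Hence the image of $\Delta_1$ has finite index in $\Gamma'_{K_1'}$. This proves (1).

If $Y$ is projective, then the period map is surjective. So $S'_{K'_1}$ is compact, proving (2).

If $\Gamma=\Gamma_K$, then Proposition 2.1 gives
$$\widehat\Delta_1\cong\widehat{\Gamma_{K_1}}\cong\widehat{\Gamma'_{K_1'}} .$$
The map $\widehat\Delta_1\to\widehat{\Gamma'_{K_1'}}$ induced by $\rho'$ has open image. By Lemma 7.1 its kernel is finite, proving (3). ∎

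*Proof of Theorem 1.2.* Conjugate varieties are isomorphic as schemes, so they have isomorphic étale fundamental groups.

Conversely, suppose that the étale fundamental groups are isomorphic. If exactly one of the surfaces is non-compact, we take it to be $S=S_K$. Then Theorem 1.3 applies to $\Gamma_K$ and $\Delta=\pi_1(Y)$. Since $\Delta$ is torsion-free and residually finite, $\rho'$ embeds it in $\Gamma'_{K'}$ as a subgroup of finite index which is dense in $K'$.

Let $\mathbf H$ be the $\mathbb Q$-group which defines $Y$. By Mostow–Prasad rigidity, $Y$ is isometric to $\rho'(\Delta)\backslash\mathbb B$. An arithmetic lattice determines its adjoint $\mathbb Q$-group. Lifting to simply connected covers, we get an isomorphism $\iota\colon\mathbf H\to\mathbf G'$ such that
$$\iota(\Delta)Z=\rho'(\Delta)Z,$$
where $Z$ is the centre of $\mathbf G'(\mathbb Q)$.

The left-hand side is a congruence subgroup, so it is the intersection of $\mathbf G'(\mathbb Q)$ with its closure in $\mathbf G'(\mathbb A_f)$. This closure is $K'Z$. Hence $\rho'(\Delta)Z=\Gamma'_{K'}Z$.

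Thus $Y$ is isometric to $S'_{K'}$, and so is isomorphic to $S'_{K'}$ or to its complex conjugate. By Proposition 2.1, both are conjugates of $S_K$. ∎
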